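\documentclass[aps,prl,twocolumn]{revtex4-2}
\usepackage{amsmath,amssymb,bm}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Error-Correcting Codes of Bounded Connectivity That Saturate
Shannon's Bound at Nearly Optimal Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
MacKay--Neal codes of length $M$, with connectivity independent of $M$
and linear-time encoding, are proved to come within $M^{-1/5}$ of the
capacity of any binary-input memoryless symmetric channel under belief
propagation with decimation. If bounded clusters of parity checks are
updated jointly, the gap is $M^{-1/2+\alpha}$ for any $\alpha>0$,
which is optimal up to $\alpha$.
\end{abstract}

\maketitle

Digital links and storage devices protect their data by coding, and
pay for this in three ways: in redundant bits, in the length of the
blocks to be processed, and in the wiring of the encoder and decoder.
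The least possible redundancy was determined by
Shannon~\cite{Shannon}. Kanter and Saad~\cite{KS} found numerically
that sparse codes, assembled from sub-matrices of different
connectivities, come close to this limit, and they singled out
finite-size behaviour as a question for further study. Here we prove
that codes of the same family reach the limit itself. They do so with
a bounded number of connections per bit, and with a finite-size
exponent arbitrarily close to the best that any code can have.

Suppose that $N$ message bits are encoded into $M$ transmitted bits,
at rate $R=N/M$. If each transmitted bit is flipped independently with
probability $f$, reliable retrieval is possible up to the capacity
\begin{equation}
C=1-H_2(f),
\end{equation}
where $H_2$ is the binary entropy. We treat this channel together with
all other binary-input memoryless symmetric (BMS) channels, which
include the Gaussian and erasure channels. At finite length a gap
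$C-R$ remains. For $0<f<1/2$ and a block error probability
$p_B\le1/4$, it is at least of order $M^{-1/2}$, whatever the code and
decoder~\cite{PPV}. A family of codes with gap $M^{-1/\mu}$ is said to
have scaling exponent $\mu$.

The thresholds extrapolated in Ref.~\cite{KS} for $R=1/3$, $1/4$ and
$1/5$ lie between $0.003$ and $0.005$ below Shannon's flip rates.
Gallager codes~\cite{Gallager} have since been proved to reach
capacity under belief propagation, first with spatial
coupling~\cite{KRU} and recently without it~\cite{KU}, but their
connectivity must diverge as the gap closes~\cite{SU}. Untransmitted
variables remove this obstacle. This was shown for erasures in
Ref.~\cite{PSU}, and for all BMS channels by Kasai~\cite{Kasai}, who
used spatially coupled MacKay--Neal (MN) codes of fixed degrees. The
results for general channels rest on density evolution, in which $M$
tends to infinity at a fixed gap. They give no finite scaling
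exponent.

Polar codes~\cite{Arikan} do have a finite exponent~\cite{GX,MHU}, and
large kernels bring it arbitrarily close to $2$~\cite{GRY,WD}. Their
graphs, however, have of order $\log M$ edges per bit, or
$\log\log M$ after pruning~\cite{pruned}. We know of no earlier code
for the binary symmetric channel that combines a bounded number of
edges per bit with a finite exponent under belief propagation.

An MN code~\cite{MacKay} is specified by an $M\times N$ matrix $A$ and
an invertible $M\times M$ matrix $B$. The message $\bm s$ and the
transmitted word $\bm t$ satisfy
\begin{equation}
\label{eq:MN}
A\bm s+B\bm t=0 \pmod 2 .
\end{equation}
Each row is a parity check, joined in the graph of the code to the
variables it contains. Untransmitted variables are called
\emph{hidden}.

One of the two procedures of Ref.~\cite{KS} brings the rows into play
gradually. We do the same, and also fix variables as they are decided.
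Precisely, a \emph{tree decoder} performs a sequence of steps that
does not depend on the received word. Each step specifies a variable
and a set of rows which, together with their unclamped variables, form
a tree rooted at that variable. Belief propagation is run from the
leaves to the root, and the root is clamped to its more probable
value, ties being broken by a fair coin. Messages needed in several
steps are stored. In the end every variable is clamped, and $p_B$ is
the probability that at least one is wrong. In a \emph{plain} decoder
every row is a separate check node with the usual update rule. In a
\emph{clustered} decoder, some disjoint groups of rows are treated as
single nodes and marginalised exactly. Our main result is the
following.

\emph{For all $\alpha>0$ and $C_0>0$ there are constants $D$ and $M_0$
with the following property. For every BMS channel $W$ of capacity
$C\ge C_0$ and every $M\ge M_0$ there is an MN code, with $B$
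triangular and at most $D$ non-zero elements in each row and column of
$[A|B]$, and a tree decoder, such that}
\begin{equation}
\label{eq:main}
R\ge C-M^{-1/\mu+\alpha},\qquad p_B\le 1/M .
\end{equation}
\emph{One may take: a) $\mu=4.714$ with a plain decoder ($\mu=3.639$
for erasure channels); b) $\mu=2$ with clusters of at most $D$ rows.
Encoding takes at most $DM$ binary additions, and decoding at most
$M^{1+\alpha}$ real arithmetic operations. The bound on $p_B$ also
holds for the same code on any channel of which $W$ is a degraded
version.}

Thus, at any fixed rate, all flip rates up to $O(M^{-1/2+\alpha})$
below Shannon's value are tolerated. We show at the end that clusters
cannot be dispensed with in b): on the erasure channel, plain tree
decoders have $\mu\ge3.27$.

The proof is conveniently phrased in the spin language of
Sourlas~\cite{Sourlas}. By linearity and symmetry we may assume that
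all variables are zero. Since only the first error matters, we analyse
each step with all earlier clamps set correctly. A message is a
log-likelihood ratio $\lambda$, with magnetisation
$m=\tanh(\lambda/2)$. The law of a message computed on a tree is that
of a BMS channel $V$. Put $\zeta(m)=\sqrt{1-m^2}$ and
$\eta(m)=H_2((1-m)/2)$, and define
\begin{gather*}
H(V)=1-C(V)=\E\,\eta(m),\qquad Z(V)=\E\,\zeta(m),\\
\Theta(V)=\E\,m^2,\qquad \Phi(V)=\min\{Z(V),\Theta(V)\}.
\end{gather*}
Small $Z$ means an almost perfect channel and small $\Theta$ an almost
useless one. We write $U\circledast V$ for the law obtained by adding
independent log-likelihood ratios, as at a variable, and
$U\boxplus V$ for that obtained by multiplying magnetisations, as at a
check. A decision based on $V$ errs with probability at most $Z(V)$,
and one has the standard relations~\cite{RU}
\begin{gather}
\Theta/(2\ln2)\le C\le\Theta\le1-Z^2,\label{eq:basic}\\
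\begin{aligned}
Z(U\circledast V)&=Z(U)Z(V),\\
Z(U\boxplus V)&\le Z(U)+Z(V),\\
\Theta(U\boxplus V)&=\Theta(U)\Theta(V),\\
\Theta(U\circledast V)&\le\Theta(U)+\Theta(V).
\end{aligned}\label{eq:rules}
\end{gather}

We also need to know how an improvement of one message propagates;
estimates of this type are familiar from Ref.~\cite{KRU}. Let $U$ be a
degraded version of $U'$, and let $\Delta$ denote the decrease of a
quantity when $U$ is replaced by $U'$. Then
\begin{gather}
\begin{aligned}
\Delta Z(U\circledast V)&=Z(V)\,\Delta Z(U),\\
\Delta Z(U\boxplus V)&\le\Delta Z(U),\\
\Delta H(U)&\le\Delta Z(U)/\ln2,
\end{aligned}\label{eq:dZ}\\
\begin{aligned}
\Delta H(U\boxplus V)&\le\Theta(V)\,\Delta H(U),\\
\Delta H(U\circledast V)&\le\Delta H(U).
\end{aligned}\label{eq:dH}
\end{gather}
The first relation follows from Eq.~(\ref{eq:rules}). For a uniform
input, the magnetisation under $U$ is a conditional expectation of
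that under $U'$. Hence $\Delta\E\,\phi(m)\ge0$ for every even concave
$\phi$. Since $\zeta''=-(1-m^2)^{-3/2}$ and
$\eta''=-[(1-m^2)\ln2]^{-1}$, the functions
\[
\zeta(m)-\zeta(\theta m),\quad \zeta(m)-\eta(m)\ln2,\quad
\theta^2\eta(m)-\eta(\theta m)
\]
are concave for $|\theta|\le1$. Averaging over the magnetisation
$\theta$ of $V$ gives the next three relations. The last follows from
the chain rule $H(U\circledast V)+H(U\boxplus V)=H(U)+H(V)$ and
$\Delta H(U\boxplus V)\ge0$.

The idea of the construction is as follows. A few layers of checks
make most variables almost perfect or almost useless. Treating them as
exactly so would leave a constant gap, while polarising them further
costs an unbounded number of layers. We place them instead on the
edges of a graph of large girth, which gives a system at very low or
very high temperature. Correlations decay exponentially in these two
dual regimes, as Kudekar and Macris showed for sparse
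codes~\cite{KM}. We use this decay to transfer the remaining coding
problem from the edges to the much smaller set of vertices, with a
negligible loss of capacity. Repetition gives a geometrically
shrinking cascade, as in Ref.~\cite{cascade}. Once few variables are
left, a full polar code on them costs only $o(M)$ edges.

The building blocks are sub-matrices that we call \emph{units}. A unit
acts on $w$ \emph{inputs} $x_1,\dots,x_w$. It has an ordered list of
\emph{outputs} $u_1,u_2,\dots$, and may declare some inputs to be
\emph{free} bits. Given the outputs and free bits, its rows can be
solved one at a time, each for a different input (its \emph{pivot}),
until all inputs are known. Suppose the inputs carry independent
messages $y_1,\dots,y_w$ of law $V$. With $u_1,\dots,u_{i-1}$ clamped,
a tree inside the unit gives $u_i$ a message of some law $V_i$. The
\emph{loss} of the unit is
\begin{equation}
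\label{eq:loss}
wC(V)-\sum_iC(V_i)-\#\{\text{free bits}\}.
\end{equation}
To evaluate it we consider the unit in isolation, with independent
uniform outputs and free bits, and with its inputs observed through
$V$. We use four types of unit, summarised in Table~\ref{tab}.

\begin{table}[b]
\caption{\label{tab}The four units. The last two live on a $k$-regular
graph with $w$ edges and girth at least $2\rho+2$, and
$\xi=(k\delta)^\rho$.}
\begin{ruledtabular}
\begin{tabular}{lcccc}
Unit & Inputs & Outputs & Condition & Loss\\ \hline
Kernel & $\ell$ & $\ell$ & none & $0$\\
Parity & $d$ & $d$ & none & $0$\\
Cycle & $w$ & $2w/k-1$ & $Z(V)\le\delta$ & $\le2w\xi$\\
Cut & $w$ & $2w/k-1$ & $\Theta(V)\le\delta$ & $\le2w\xi$\\
\end{tabular}
\end{ruledtabular}
\end{table}

1) A \emph{kernel unit} has $\ell$ new hidden outputs and the $\ell$
rows $\bm x=G\bm u$, where $G$ is invertible. Treated as a cluster, it
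gives the exact posterior of $u_i$ given $\bm y$ and $u_{<i}$, so its
loss is zero by the chain rule. Ar{\i}kan's unit has the rows
$x_1=u_1+u_2$ and $x_2=u_2$. It is already a tree, so it needs no
cluster, and it gives $V_1=V\boxplus V$ and $V_2=V\circledast V$.

2) A \emph{parity unit} has the single row $\sigma=x_1+\dots+x_d$,
with pivot $x_d$. Its outputs are $\sigma,x_1,\dots,x_{d-1}$, in this
order, and only $\sigma$ is a new variable. The posteriors are again
exact and the loss is zero. The law at $\sigma$ has
$\Theta=\Theta(V)^d$.

For the other two units, take a connected $k$-regular graph $\Gamma$,
$k\ge4$, of girth at least $2\rho+2$. Erd\H{o}s and Sachs~\cite{ES}
showed that girth at least $g$ is attainable with at most
$4\sum_{i=1}^{g-2}(k-1)^i$ vertices. We may therefore assume that the
number of edges satisfies
\begin{equation}
\label{eq:size}
w\le k^{2\rho+2}.
\end{equation}
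The inputs $x_e$ sit on the edges. We order the vertices, call the
first one $v_0$, and put a new hidden output $u_v$ on every
$v\ne v_0$. The \emph{ball} of $v$ consists of the edges that meet a
vertex at distance less than $\rho$ from $v$. It is a tree, with edges
at depths $1,\dots,\rho$. A \emph{branch} of an edge $e$ is the set of
vertices at distance less than $\rho$, in $\Gamma-e$, from one end of
$e$. The two branches span disjoint trees, so one of them avoids
$v_0$. We put $\xi=(k\delta)^\rho$, where $\delta<1/k$.

3) A \emph{cycle unit} is used when $Z(V)\le\delta$. Its rows are
$u_v=\sum_{e\ni v}x_e$ for $v\ne v_0$. The edges outside a fixed
spanning tree are free, and the tree edges are solved from the leaves
towards $v_0$. The message to $u_v$ is computed on its ball. It uses
the row of $v$ and the rows of earlier vertices at distance less than
$\rho$.

To bound the loss, let $V_v'$ be the law obtained when the edges at
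depth $\rho$ are also revealed. Given their values, all the unused
observations and earlier outputs are conditionally independent of
$u_v$. Hence
\begin{equation}
\label{eq:sandwich}
H(V_v')\le H(u_v\,|\,\bm y,u_{<v}).
\end{equation}
Revealing an edge at depth $\rho$ lowers the $Z$ of its message by at
most $\delta$. By Eq.~(\ref{eq:dZ}), applied to one input at a time,
each step inwards multiplies the largest such change by at most
$(k-1)\delta$. The row of $v$ multiplies it by at most $k$. Thus
$H(V_v)-H(V_v')\le\xi/\ln2$, and summing Eq.~(\ref{eq:sandwich}) gives
\[
\sum_vH(V_v)\le H(\bm u\,|\,\bm y)+2w\xi\le wH(V)+2w\xi .
\]
The outputs and free bits number $w$ together, so the loss equals
$\sum_vH(V_v)-wH(V)\le2w\xi$.

Once all outputs are clamped, each free edge is decided from the rows
of a branch that avoids $v_0$. By Eq.~(\ref{eq:rules}) the decision
has $Z\le\delta[(k-1)\delta]^\rho\le\xi$. Free edges clamped earlier
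can only lower this value.

4) A \emph{cut unit} is used when $\Theta(V)\le\delta$. It is a
two-spin Sourlas code, with a row $x_e=u_v+u_{v'}$ for each edge
$e=\{v,v'\}$, where $u_{v_0}=0$. It has no free bits. The message to
$u_v$ is computed on its ball, with the earlier outputs clamped.

Now let $V_v'$ be obtained by revealing all outputs at distance
$\rho$. These separate $v$ from the rest of $\Gamma$, so
Eq.~(\ref{eq:sandwich}) holds again. By Eq.~(\ref{eq:dH}), a change of
entropy is multiplied by at most $\delta$ along an edge, and changes
at most add at a vertex. Hence $H(V_v)-H(V_v')\le\xi$, and
\begin{equation}
\label{eq:cut1}
\sum_vC(V_v)\ge I(\bm u;\bm y)-w\xi .
\end{equation}
Each $x_e$ is uniform, so the chain rule over the edges gives
\begin{equation}
\label{eq:cut2}
I(\bm u;\bm y)=\sum_e\,[\,C(V)-I(y_e;y_{<e})\,].
\end{equation}
We have $I(y_e;y_{<e})\le I(x_e;y_{\ne e})$. Take a branch of $e$ that
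avoids $v_0$, say the one at $v$, and reveal all outputs outside it,
including $u_{v'}$. The information about $x_e$ is then that about the
root $u_v$ of a tree of depth $\rho$ with known boundary. By
Eqs.~(\ref{eq:basic}) and (\ref{eq:rules}) it is at most
$[(k-1)\delta]^\rho\le\xi$. Equations (\ref{eq:cut1}) and
(\ref{eq:cut2}) now bound the loss by $2w\xi$.

The remaining ingredient is the speed at which kernel units polarise.
Applying $g$ generations of them to a channel $V$ produces $b=\ell^g$
channels $V_1,\dots,V_b$. For every sufficiently small $a>0$ there is
a constant $c\ge1$, independent of $V$ and $g$, such that
\begin{equation}
\label{eq:polar}
\frac1b\sum_{i=1}^b\Phi(V_i)^a\le c\,b^{-1/\mu+3a}.
\end{equation}
For Ar{\i}kan's unit this holds with $\mu=4.714$, and with $\mu=3.639$
for erasure channels. Indeed, Ref.~\cite{MHU} proves this bound for
the average of $[Z(1-Z)]^a$ (Lemma~6, with the function constructed
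for Theorem~2), and $\Phi\le4Z(1-Z)$ by Eq.~(\ref{eq:basic}). Note
that all our units map erasure channels to erasure channels.

Equation (\ref{eq:polar}) also holds with $\mu=2$, if $\ell$ is a
large power of two depending only on $a$, and $G$ is chosen according
to the channel it acts on. This is in substance the result of
Refs.~\cite{GRY,WD}. We derive the uniform version needed here, using
their ideas. By iteration, it suffices to find for each $V$ a kernel
with
\begin{equation}
\label{eq:onestep}
\sum_{i=1}^{\ell}\Phi(V_i)^a\le\ell^{1/2+3a}\,\Phi(V)^a .
\end{equation}

Suppose first that $z=\Phi(V)\le\ell^{-2}$. Let $G$ be the product of
$\log_2\ell$ Ar{\i}kan generations, and follow whichever of $Z$ and
$\Theta$ equals $z$. By Eq.~(\ref{eq:rules}), each generation squares
it for one descendant and at most doubles it for the other. An output
that has been squared $j$ times therefore has
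$\Phi\le(\ell z)^{2^j}$. Fix $j_0$ with $a(2^{j_0}-1)\ge1$. Outputs
with $j\ge j_0$ contribute at most $(\ell z)^a/\ell$ each to the sum.
The others number at most $(1+\log_2\ell)^{j_0}$ and contribute at
most $(\ell z)^a$ each. This gives Eq.~(\ref{eq:onestep}) for large
$\ell$.

Suppose next that $\Phi(V)>\ell^{-2}$. Draw $G$ uniformly among
invertible matrices. Two distinct inputs then share their first $i$
outputs with probability at most $2^{-i}$. Call a quantity negligible
if it decays faster than any power of $\ell$, uniformly in $V$, and
put $\Lambda=\sqrt\ell\,\ln\ell$. The variables
$\iota_j=-\log_2P(x_j|y_j)$ are independent and non-negative, with
mean $H=H(V)$ and $\E\,2^{\iota_j}\le2$. By Bernstein's inequality,
\[
2^{-\ell H-\Lambda}\le P(\bm x|\bm y)\le2^{-\ell H+\Lambda}
\]
except with negligible probability. At most $2^{\ell H+\Lambda}$ words
satisfy the lower bound. Hence $\bm y$ and the first
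$i_+=\lceil\ell H+2\Lambda\rceil$ outputs identify $\bm x$ with
negligible error. By Fano's inequality, $\sum_{i>i_+}H(V_i)$ has
negligible mean. For $i_-=\lfloor\ell H-2\Lambda\rfloor$, Jensen's
inequality gives
\[
\E_G\,H(u_{\le i_-}|\,\bm y)\ge-\E\log_2[P(\bm x|\bm y)+2^{-i_-}].
\]
The right side is $i_-$ up to a negligible term, so
$\sum_{i\le i_-}C(V_i)$ also has negligible mean. (Either sum may be
empty.) Some $G$ makes both sums negligible. By Eq.~(\ref{eq:basic}),
$\Phi(V_i)$ is then negligible outside $i_-<i\le i_+$. The left side
of Eq.~(\ref{eq:onestep}) is thus at most
$4\Lambda+3\le\ell^{1/2+a}$, and $\Phi(V)^a>\ell^{-2a}$ completes the
argument.

We now assemble the units into a block of $n$ transmitted bits. A
\emph{class} is a set of variables whose messages have a common law
and are computed on disjoint trees, so that they are independent. The
transmitted bits form the first class, with law $W$. To apply a unit
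with $w$ inputs to a class, we divide the class into groups of $w$ and
attach a copy of the unit to each group. The fewer than $w$ variables
left over are \emph{frozen} by rows $x=0$. For each $i$, the $i$th
outputs of the copies form a new class, of law $V_i$. Their trees are
disjoint because different copies have different inputs.

Decoding is recursive. To decode a class, we take $i=1,2,\dots$ in
turn, compute the message to the $i$th output of every copy, and
decode the class of these outputs. We then decide the free bits and
read the remaining variables off their pivot rows. Every decision is
made on a tree, since a tree inside a unit remains a tree when the
disjoint trees of its inputs are attached.

We may assume that $\alpha$ is small. Put $a=\alpha/10\le1/300$,
$q=\lceil17/a\rceil$, $\beta=C_0/4$ and
$J=\lceil\log_2\log_2n\rceil$. There are stages $j=0,1,\dots,J$,
followed by a final stage. The graphs have degree $k_j=16$ for
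$j\ge1$, while the constant $k_0\ge16$ is fixed below. The other
parameters are
\begin{equation}
\label{eq:param}
\delta_j=k_j^{-1-q(j+1)^2},\qquad
\rho_j=\left\lceil\frac{4\ln n}{q(j+1)^2\ln k_j}\right\rceil .
\end{equation}
With Eq.~(\ref{eq:size}) they give
\begin{equation}
\label{eq:xi}
\xi_j\le n^{-4},\qquad w_j\le k_j^4\,n^{8/[q(j+1)^2]} .
\end{equation}
All asymptotic estimates below are uniform in $W$.

Stage $0$ is designed to create few hidden variables. Choose constants
$d$ and $T$ with $(1-\delta_0^2)^d\le\delta_0$ and
$(1-1/d)^T\le1/k_0$. A class of transmitted bits with $Z\le\delta_0$
receives a cycle unit. Otherwise it receives a parity unit. The
resulting class of variables $\sigma$ has $\Theta\le\delta_0$, by
Eq.~(\ref{eq:basic}), and receives a cut unit. The other $d-1$ classes
consist of transmitted bits, and are treated by the same rule, for $T$
generations in all. At most $n/k_0$ transmitted bits then remain. The
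cycle and cut units have at most $n$ inputs in total, and hence at
most $2n/k_0$ outputs. The classes passed to stage $1$ therefore
contain $S_0\le3n/k_0$ variables.

Each $\sigma$ occurs in exactly two rows: its parity row, and either a
cut row or a freezing row. We eliminate it by replacing these rows by
their sum, with pivot $x_d$. This changes none of the other messages,
since $\boxplus$ is associative.

In stage $j\ge1$, every class first receives
$g_j=\lceil5\log_2(8c\,\delta_j^{-a})\rceil=O(j^2)$ generations of
Ar{\i}kan units. Of the resulting classes, those with $Z\le\delta_j$
receive a cycle unit, and the remaining ones with $\Theta\le\delta_j$
receive a cut unit. The rest are passed on unchanged. Since
$1/4.714-3a>1/5$, Eq.~(\ref{eq:polar}) and Markov's inequality show
that the unchanged classes contain at most $S_{j-1}/8$ variables. The
cycle and cut units have at most $2S_{j-1}/16$ outputs. The number of
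variables passed on thus obeys
\begin{equation}
\label{eq:shrink}
S_j\le S_{j-1}/4,\qquad S_J\le n/(\log_2n)^2 .
\end{equation}

In the final stage, we split each class into $O(\log n)$ parts whose
sizes are powers of $\ell$. Kernel units are applied to each part
until every class is a single variable. We use Ar{\i}kan's unit in
case a) and the large kernels in case b); the latter are the only
clusters in the code. A single variable is declared free if its law
has $Z\le n^{-4}$, and is frozen otherwise.

Four properties of the block have to be checked. The first is
sparseness. A row contains at most $\max\{d+2,k_0+1,\ell+1\}$
variables. A transmitted bit lies in at most $T+2$ rows. A hidden
variable lies in at most $\max\{k_0,\ell\}$ rows as an output and at
most two as an input. By Eq.~(\ref{eq:shrink}), the number of hidden
variables is at most
\begin{equation}
\label{eq:hidden}
\frac{2n}{k_0}+\frac{3n}{k_0}\sum_{j\ge1}\frac{g_j+1}{4^{j-1}}
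+\frac{n}{\log_2n}.
\end{equation}
The series converges and does not depend on $k_0$. We fix $k_0$ so
that (\ref{eq:hidden}) is at most $\beta n$ for large $n$. All row and
column weights are then bounded in terms of $\alpha$ and $C_0$.

The second is the rate. Before the final stage there are $O(J^3)$
generations. By Eq.~(\ref{eq:xi}), each contains at most
\begin{equation}
\label{eq:classes}
d^T\prod_{j=0}^Jw_j\prod_{j=1}^J2^{g_j}\le n^{16/q}\,2^{O(J^3)}
\end{equation}
classes. For large $n$ there are thus at most $n^a$ such classes in
all, and no unit has more than $n^a$ inputs.

Consider the number of free bits plus the sum of the capacities of all
variables in the current classes. It starts at $nC$ and ends at the
total number $N_n$ of free bits. Freezing the leftover variables
lowers it by at most $n^{2a}$. The cycle and cut units have at most
$2n$ inputs in total, and lower it by at most $4n^{-3}$. A variable
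frozen in the final stage has either capacity at most $n^{-4}$, or
$\Phi>n^{-4}$. By Eq.~(\ref{eq:polar}), each of the $O(n^a\log n)$
parts yields at most $c\,n^{1-1/\mu+7a}$ variables of the second kind.
Hence, for large $n$,
\begin{equation}
\label{eq:dim}
N_n\ge nC-n^{1-1/\mu+9a}.
\end{equation}

The third is reliability. A first error can occur only at a free bit.
There are at most $n$ of these, and each is decided with
$Z\le n^{-4}$, so the block fails with probability at most $n^{-3}$.
On a better channel, with the corresponding likelihoods, the law on
every tree improves and the bound persists.

The fourth is the cost of decoding. The units have $O(n)$ outputs and
free bits in total. With the input messages stored, each requires
$O(n^a)$ operations, giving $O(n^{1+a})$ for the block.

Such a block is not yet an MN code, because its hidden variables obey
linear constraints, whereas the vector $\bm s$ in Eq.~(\ref{eq:MN})
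must be arbitrary. The block is, however, triangular. Taking the units
in the reverse of their order of creation, every non-free variable is
the pivot of exactly one row, whose other variables are free or
already computed. We remove the constraints by chaining blocks of
increasing size.

Block $0$ consists of $\lceil\sqrt M\rceil$ repetition codes of length
$\lceil(4/C_0)\ln M\rceil$. Each is a path of rows $t_i+t_{i+1}=0$
with one free bit. As $Z(W)^2\le1-C_0$, each fails with probability at
most $M^{-2}$. Let $M'$ be the number of positions that remain. Blocks
$1,2,\dots$ are built as above, and their lengths $n_1<n_2<\dots$ are
those numbers $\lfloor M'/2^i\rfloor$, $i\ge1$, that are at least
$\sqrt M$. The $O(\sqrt M)$ positions still unused are frozen.

By Eqs.~(\ref{eq:hidden}) and (\ref{eq:dim}), block $i\ge1$ has at
least $(3\beta-o(1))n_i$ free \emph{transmitted} bits. Block $i+1$ has
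at most $\beta(2n_i+1)$ hidden variables, and block $1$ has at most
$\sqrt M$. We can therefore assign to every non-free hidden variable
$h$ its own free transmitted bit $t_h$ in the preceding block. We
introduce a message bit $s_h$ and substitute
\begin{equation}
\label{eq:mask}
h=s_h+t_h
\end{equation}
in all rows. Free hidden variables become message bits as they stand.
For each free transmitted bit $t$ that was not assigned, we add a
message bit $s$ and the row $s+t=0$. The number $N$ of message bits
now equals the total number of free bits, and the largest row and
column weights have at most doubled.

The row whose pivot was $h$ now takes $t_h$ as its pivot. Every
transmitted bit is then the pivot of exactly one row, and there are
$M$ rows. List the rows $s+t=0$ first, and then the blocks from last
to first, each in its own triangular order. Apart from its pivot, each
row contains only message bits and earlier pivots. So $B$ is
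triangular with unit diagonal, and $\bm t=B^{-1}A\bm s$ is found by
substitution in at most $DM$ additions.

The decoder takes the blocks from first to last. When it reaches a
block, the bits $t_h$ in its rows are already clamped, and
Eq.~(\ref{eq:mask}) changes messages only by known signs. The previous
analysis therefore applies on the graph of $[A|B]$ itself. Summing
over the blocks,
\begin{align*}
p_B&=O(M^{-3/2}\log M),\\
N&\ge CM-O(\sqrt M\log M)-O(M^{1-1/\mu+9a}),
\end{align*}
and decoding takes $O(M^{1+a})$ operations. Since $\alpha=10a$, this
proves the main result.

We finally show that plain tree decoders cannot reach the exponent $2$
on all channels. Let $\mu_0=1/\log_2(\sqrt5-1)=3.27\ldots$.
\emph{On the erasure channel with erasure probability $f\in(0,1)$, any
MN code of large length that attains $p_B\le1/M$ with a plain tree
decoder satisfies}
\begin{equation}
\label{eq:converse}
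C-R\ge c_f\,M^{-1/\mu_0},
\end{equation}
\emph{where $c_f>0$ depends only on $f$.} No bound on the connectivity
is assumed here.

Let $P_j(p)$ be the probability that the root of step $j$ has a zero
log-likelihood ratio at erasure probability $p$, when all earlier
clamps are correct. A tie is resolved wrongly half of the time, so
$P_j(f)\le2/M$. A variable sends an erasure when all its incoming
messages are erased, and a check does so when at least one is. Unless
it is constant, the event in question is therefore an AND/OR formula
in at most $M$ erasure indicators, each occurring once. For such
read-once formulas Boppana~\cite{Boppana} proved that
\begin{equation}
\label{eq:boppana}
P_j'(p)\le M^{1/\mu_0}\,H_2(P_j(p))/H_2(p).
\end{equation}

Put $p=1-R+M^{-1/2}$. If $p\ge(1+f)/2$, Eq.~(\ref{eq:converse}) is
immediate. Otherwise, for a uniform message and received word $\bm y$,
the chain rule gives
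\[
\sqrt M=N-(1-p)M\le H(\bm s\,|\,\bm y)\le\sum_jP_j(p).
\]
There are $N+M\le2M$ steps, so $P_j(p)\ge1/(2\sqrt M)$ for some $j$.
In particular $p>f$. Integrating Eq.~(\ref{eq:boppana}) from $f$ to
$p$ yields
\[
\int_{2/M}^{1/(2\sqrt M)}\frac{dP}{H_2(P)}\le
M^{1/\mu_0}\int_f^p\frac{dp'}{H_2(p')} .
\]
The left side tends to $(\ln2)^2$, and the integrand on the right is
bounded in terms of $f$. Thus $p-f=C-R+M^{-1/2}$ is at least of order
$M^{-1/\mu_0}$. As $\mu_0>2$, this proves Eq.~(\ref{eq:converse}). The
best exponent of plain tree decoding on the erasure channel therefore
lies between $3.27$ and $3.639$.

In summary, MN codes of bounded connectivity saturate Shannon's bound
on every BMS channel, with linear-time encoding, vanishing block error
and a length polynomial in the inverse gap. With bounded clusters the
scaling exponent is arbitrarily close to optimal. The result is
asymptotic. The constants $D$ and $M_0$ given by the proof are very
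large, whereas Refs.~\cite{KS} and \cite{Kasai} use rows of weight at
most five and six. The code is designed for a given channel, and we
have not analysed the cost of this design. It remains to be seen
whether a finite exponent can be obtained with such low connectivity,
or with fully parallel updates and no decimation.

\end{document}
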